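\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Hydrodynamic Limit with Physical Vacuum]{Hydrodynamic Limit of the
Three-Dimensional Boltzmann Equation to the Compressible Euler Equations
with Physical Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the hydrodynamic limit of the hard-sphere Boltzmann equation when
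the limiting gas is bounded by a physical vacuum, that is, by a front with
nonzero acceleration. We prove that every smooth three-dimensional Euler flow of
this type is, on a short time interval independent of the Knudsen number, a limit
of nonnegative Boltzmann solutions with prepared initial data. The convergence is
uniform in time and space, including across the front. No symmetry, smallness or
analyticity is assumed, and the entropy may vary. The main step is to surround the
gas by a stably stratified atmosphere of vanishing mass. In suitable variables, the
singular part of the Euler equations is then skew-symmetric and commutes with
conormal Lie derivatives up to bounded terms. This yields vacuum-free Euler flows
that have a common life span and converge to the given flow. As a consequence, for
every adiabatic exponent, the flow is also a vanishing dissipation limit of the
Navier--Stokes--Fourier equations.
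\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\T^3$ be a flat torus of any size. The distribution $F^\epsilon(t,x,v)\ge0$
of a gas of hard spheres, with $x\in\T^3$ and $v\in\R^3$, obeys the Boltzmann equation
\begin{equation}\label{B}
\partial_tF^\epsilon+v\cdot\nabla_xF^\epsilon=\frac1\epsilon Q(F^\epsilon,F^\epsilon).
\end{equation}
Here $\epsilon>0$ is the Knudsen number and
\[
Q(F,G)=\iint_{\R^3\times\mathbb S^2}|(v-v_*)\cdot e|\,(F'_*G'-F_*G)\dd e\dd v_*,
\]
where primes and stars denote evaluation at $v_*$, $v'=v-((v-v_*)\cdot e)e$ and
$v'_*=v+v_*-v'$. As $\epsilon\to0$, $F^\epsilon$ formally tends to a local Maxwellian
\[
M_{[\rho,u,\theta]}=\rho\,(2\pi\theta)^{-3/2}\exp\Big(-\frac{|v-u|^2}{2\theta}\Big),
\]
whose density, velocity and temperature solve the Euler equations
\begin{equation}\label{E}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
\rho(u_t+u\cdot\nabla u)+\nabla p=0,\qquad p=\rho\theta,\\
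\theta_t+u\cdot\nabla\theta+(\gamma-1)\theta\dv u=0,
\end{cases}
\end{equation}
with $\gamma=\frac53$. We study this limit for a gas that occupies a moving region
$\Omega(t)$, has bounded entropy, and satisfies the {\it physical vacuum condition}
\begin{equation}\label{PV}
\theta(t,x)\simeq\operatorname{dist}(x,\partial\Omega(t))\qquad\text{in }\Omega(t).
\end{equation}

In 1949, von Neumann \cite{vN} questioned the use of \eqref{E} at a front that
advances into a vacuum, since the mean free path there exceeds the distance to the
front. Jang--Masmoudi recall his question at the end of their work on the physical
vacuum \cite[\S7]{JM}. We answer it in the following form: {\it is a solution of
\eqref{E}--\eqref{PV} a limit of solutions of \eqref{B}?}

\subsection{Euler flows with vacuum}
If the sound speed is smooth across the front, \eqref{E} is a symmetric hyperbolic
system and the front moves without acceleration; see Makino--Ukai--Kawashima
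\cite{MUK}. Condition \eqref{PV}, introduced by Liu \cite{Liu}, is the regime in
which the pressure accelerates the front. Local well-posedness in three dimensions
is due to Coutand--Shkoller \cite{CS}, Jang--Masmoudi \cite{JM} and Ifrim--Tataru
\cite{IT} for isentropic flow, and to Liu--Luo \cite{LL} for variable entropy.
Sideris \cite{Sid} constructed global affine examples.

\subsection{Hydrodynamic and vanishing dissipation limits}
For smooth flows, the limit from \eqref{B} to \eqref{E} was justified by Nishida
\cite{Nis}, Caflisch \cite{Caf}, Ukai--Asano \cite{UA}, Lachowicz \cite{Lac} and
Guo--Jang--Jiang \cite{GJJ}. For Riemann solutions, see \cite{HWWY,CKK}. All of
these results require a positive lower bound for the density.

More is known for viscous fluids. The inviscid limit holds for degenerate
viscosities when the sound speed is smooth up to the vacuum \cite{GLZ,ZZZ}, which
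excludes \eqref{PV}. Hu--Xin--Yuan \cite{HXY} treated a class of expanding
spherically symmetric solutions of the viscous free boundary problem.
One-dimensional rarefaction waves with vacuum were obtained in \cite{HLW,LWW} from
data in which the vacuum is cut off at a level that vanishes with the dissipation.
We also use prepared data. To our knowledge, no limit from \eqref{B} to a flow
satisfying \eqref{PV} has been proved before.

Our strategy is to approximate the flow by smooth solutions of \eqref{E} without
vacuum. Such solutions are easy to produce for a time that depends on the
approximation. A common life span is harder to obtain, for three reasons:
\begin{enumerate}
\item[(i)] The front pushes on any gas placed outside it. To remain smooth, this
gas must be accelerated by its own pressure gradient, which forces
$|\nabla\log p|\simeq\theta^{-1}$ on both sides of the front.
\item[(ii)] The linearized equations then contain terms of order zero and size
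$\theta^{-1/2}$, which are not uniformly bounded.
\item[(iii)] The natural energy is weighted by the density, which tends to zero in
the whole exterior. A disturbance that is negligible in the gas may be large there.
\end{enumerate}
We resolve (i) by an atmosphere whose temperature has a minimum of order $\eta$
near the front and grows linearly away from it. Its entropy increases outward, so
the terms in (ii) are skew-symmetric for an energy of the type used by Eckart
\cite{Eck}. Outside the front, the pressure decays like a power $-\kappa$ of the
distance. Difficulty (iii) is resolved by the choice $2<\kappa<3$: the upper bound
makes the influence of the atmosphere on the gas small enough, and the lower bound
turns the weighted energy into a Lipschitz estimate. We use conormal derivatives as
in \cite{Gues,MR}, and we count time derivatives in the energy as in \cite{KM}.

The paper is organized as follows. The results are stated in \S2. In \S3, we
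construct the atmosphere and describe the structure of the equations around it.
The uniform estimates are proved in \S4 and transferred to the original variables
in \S5. The limits $\epsilon\to0$ are taken in \S6. The appendix states the known
results that we use.

\section{Main Theorems}
We set $n=\frac1{\gamma-1}$, so that $\frac1{n+1}+\frac1\gamma=1$, and
$\langle v\rangle=1+|v|$. In \S\S3--5, the constants in $\lesssim$ and $\simeq$ do
not depend on $\eta\in(0,1]$.

Let $\phi,S\in C^\infty(\T^3)$. Suppose that $\Gamma=\{\phi=0\}$ is nonempty and
that $\nabla\phi\ne0$ on $\Gamma$. On $\Omega=\{\phi>0\}$, put
\begin{equation}\label{data}
\rho_0=(n+1)\phi^ne^{-S},\qquad\theta_0=\frac{\phi\,e^S}{n+1}.
\end{equation}
These are exactly the data satisfying \eqref{PV} whose temperature and entropy are
smooth up to the boundary.

\begin{definition}\label{def}
A smooth physical vacuum flow on $[0,T]$ is a map
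$X\in C^\infty([0,T]\times\overline\Omega;\T^3)$ such that $X(0,y)=y$, each
$X(t,\cdot)$ is an embedding, and the functions defined by
\[
\rho\circ X=\rho_0J^{-1},\qquad u\circ X=X_t,\qquad
\theta\circ X=\theta_0J^{1-\gamma},\qquad J=\det DX,
\]
solve \eqref{E} in $\Omega(t)=X(t,\Omega)$. We extend $\rho$, $\rho u$,
$\rho\theta$ and $M_{[\rho,u,\theta]}$ by zero outside $\Omega(t)$.
\end{definition}

\begin{theorem}[Uniform Life Span without Vacuum]\label{T1}
Let $\gamma>1$, and let $(\rho,u,\theta)$ be a smooth physical vacuum flow on
$[0,T]$. There exist $T_*\in(0,T]$ and $C>0$ with the following property. For every
$\eta\in(0,1]$, system \eqref{E} has a solution
$(\rho^\eta,u^\eta,\theta^\eta)\in C^\infty([0,T_*]\times\T^3)$ with
$\rho^\eta>0$ and $\theta^\eta>0$ such that, for $0\le t\le T_*$,
\begin{align}
&\|(u^\eta,\theta^\eta)(t)\|_{W^{1,\infty}(\T^3)}\le C,\label{lip}\\
&\|(u^\eta-u,\theta^\eta-\theta)(t)\|_{L^\infty(\Omega(t))}\le C\eta,\qquad
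\|(\rho^\eta-\rho)(t)\|_{L^\infty(\T^3)}\le C\eta^{\min\{1,n\}}.\label{rate}
\end{align}
\end{theorem}

\begin{theorem}[Hydrodynamic Limit]\label{T2}
Let $\gamma=\frac53$, and let $(\rho,u,\theta)$ and $T_*$ be as in Theorem
\ref{T1}. For all small $\epsilon>0$, there is a nonnegative strong solution
$F^\epsilon$ of \eqref{B} on $[0,T_*]\times\T^3\times\R^3$ such that, for every $k\ge0$,
\begin{equation}\label{lim}
\lim_{\epsilon\to0}\ \sup_{[0,T_*]\times\T^3}\int_{\R^3}\langle v\rangle^k
\big|F^\epsilon-M_{[\rho,u,\theta]}\big|\dd v=0.
\end{equation}
\end{theorem}

Theorem \ref{T1} also applies to the Navier--Stokes--Fourier equations
\begin{equation}\label{NSF}
\begin{cases}
\rho_t+\dv(\rho u)=0,\qquad
\rho(u_t+u\cdot\nabla u)+\nabla p=\epsilon\dv\mathbb S,\\
n\rho(\theta_t+u\cdot\nabla\theta)+p\dv u
=\epsilon\,\mathbb S:\nabla u+\epsilon\dv(\mu_3\nabla\theta).
\end{cases}
\end{equation}
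Here $\mathbb S=\mu_1(\nabla u+\nabla u^\top)+\mu_2\dv u\,\mathbb I$, and the
$\mu_i$ are smooth functions of $(\rho,\theta)\in(0,\infty)^2$ with $\mu_1>0$,
$2\mu_1+3\mu_2\ge0$ and $\mu_3>0$. Constant coefficients and the Chapman--Enskog
laws are included.

\begin{corollary}[Vanishing Dissipation Limit]\label{C1}
Let $\gamma>1$, and let $(\rho,u,\theta)$ and $T_*$ be as in Theorem \ref{T1}. For
all small $\epsilon>0$, system \eqref{NSF} has a smooth solution on
$[0,T_*]\times\T^3$ with positive density and temperature such that
$(\rho^\epsilon,\rho^\epsilon u^\epsilon,\rho^\epsilon\theta^\epsilon)
\to(\rho,\rho u,\rho\theta)$ uniformly as $\epsilon\to0$.
\end{corollary}

\begin{remark}
The results have three limitations. First, the initial data are prepared: they
contain an atmosphere that disappears as $\epsilon\to0$. We do not treat the exact
datum $M_{[\rho,u,\theta]}|_{t=0}$, which has a collisionless region. Second,
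$T_*$ may be smaller than $T$, since the atmosphere is itself a nonlinear Euler
flow. Third, we obtain no rate in $\epsilon$.
\end{remark}

\section{Reformulation}
Extend $X$ smoothly to $[0,T]\times\T^3$ with $X(0,y)=y$, and decrease $T$ so that
each $X(t,\cdot)$ is a diffeomorphism. In \S\S3--4, all derivatives are taken in
$(t,y)$. The momentum equation for the given flow says that
\begin{equation}\label{f0}
f_0:=e^{-S}J^{\gamma-1}(DX)^\top X_{tt}+\nabla\phi
-\frac{\gamma\phi}{n+1}\nabla\log J
\quad\text{vanishes on }\{\phi\ge0\}.
\end{equation}

\subsection{The atmosphere}
Fix $\kappa\in(2,3)$ such that
\[
a:=\tfrac12(n+1+\kappa)\notin\mathbb Z.\qquad\text{Then }\tfrac32<a<n+2.
\]
Choose a positive $b\in C^\infty(\R)$ with $b(\xi)=\frac1{n+1}+\frac1\kappa$ for
$\xi\le0$ and $b(\xi)=\xi^{-a}$ for $\xi\ge1$. Define
\[
\beta(z)=b\Big(\frac z\eta\Big),\qquad
\Theta(z)=\frac z{n+1}+\int_z^\infty\beta,\qquad
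P'=\frac P\Theta,\qquad\lim_{z\to\infty}\frac{P(z)}{z^{n+1}}=1.
\]
Thus $\Theta'=\frac1{n+1}-\beta$. For $z\le0$, we have $\Theta'=-\frac1\kappa$, so
$P$ is a multiple of $\Theta^{-\kappa}$. For $z\ge\eta$, we have
$\Theta^{-1}-(n+1)z^{-1}=O(\beta/z)$, so $P=z^{n+1}(1+O(\beta))$. By scaling,
\begin{align}
&\Theta\simeq\eta+|z|,\quad\Theta-\tfrac z{n+1}\simeq\Theta\beta,\quad
P\beta^2\simeq\eta^{2a}\Theta^{-\kappa}&&\text{for all }z,\label{w1}\\
&\beta\simeq(\eta/\Theta)^a,\quad P\simeq\Theta^{n+1},\quad
|P'-(n+1)z^n|\lesssim\Theta^n\beta&&\text{for }z\ge0.\label{w2}
\end{align}
From now on, $\beta$, $\Theta$ and $P$ are evaluated at $z=\phi(y)$. With
$\varrho=P/\Theta$ and $\tau=\log P$,
\begin{equation}\label{tau}
\nabla\tau=\frac{\nabla\phi}\Theta,\qquad
\nabla\Big(\log\Theta-\frac\tau{n+1}\Big)=-\beta\nabla\tau,\qquad
\nabla\log\varrho=\Big(\frac1\gamma+\beta\Big)\nabla\tau.
\end{equation}

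\subsection{New variables}
We use $X$ as a change of coordinates and look for a solution in the form
\begin{equation}\label{ans}
u^\eta\circ X=X_t+DX\,w,\qquad p^\eta\circ X=PJ^{-\gamma}e^q,\qquad
\theta^\eta\circ X=\Theta J^{1-\gamma}e^{S+\Lambda},
\end{equation}
where
\[
\Lambda=\lambda+s,\qquad\lambda=\frac q{n+1}+\sigma.
\]
The unknown is $U=(w,q,\sigma,s)$. For positive solutions, \eqref{E} is equivalent to
\[
D_tu+\theta\nabla_x\log p=0,\qquad D_t\log p+\gamma\dv_xu=0,\qquad
D_t\Big(\log\theta-\frac{\log p}{n+1}\Big)=0,
\]
where $D_t$ is the material derivative. In the new coordinates, $D_t$ becomes
$\cD=\partial_t+w\cdot\nabla$, and $\dv_xu^\eta=\cD\log J+\dv w$. Multiply the first
equation by $e^{-S-\Lambda}J^{\gamma-1}(DX)^\top$ and use \eqref{tau} in the third.
We find that \eqref{ans} solves \eqref{E} if $E(U)=(E_1,\dots,E_4)$ vanishes, where
\begin{equation}\label{sys}
\begin{split}
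E_1&=e^{-\Lambda}\big(G\cD w+B_1w+B_2(w,w)+f\big)+\Theta\nabla q\\
&\qquad+(1-e^{-\Lambda})(\nabla\phi-\gamma\Theta\nabla\log J),\\
E_2&=\gamma^{-1}\cD q+\dv w+\gamma^{-1}w\cdot\nabla\tau,\\
E_3&=\beta^{-1}\cD\sigma-w\cdot\nabla\tau,\\
E_4&=\cD s+w\cdot\nabla S.
\end{split}
\end{equation}
The coefficients
$(G,B_1,B_2)=e^{-S}J^{\gamma-1}(DX)^\top(DX,2DX_t,D^2X)$ are smooth and independent
of $\eta$, and $G$ is positive definite. The source is
\begin{equation}\label{f}
f=f_0-\gamma\Big(\Theta-\frac\phi{n+1}\Big)\nabla\log J.
\end{equation}

\subsection{Conormal derivatives}
Choose $\ell>0$ such that $\nabla\phi\ne0$ on the collar $\{|\phi|\le4\ell\}$. The
flow of $\partial_z:=|\nabla\phi|^{-2}\nabla\phi$ identifies the collar with
$\Gamma\times[-4\ell,4\ell]$, with $z=\phi$. Let $\chi=\chi(\phi)$ be a smooth cutoff
that equals $1$ for $|\phi|\le2\ell$ and $0$ for $|\phi|\ge3\ell$. The letter $Z$
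denotes any of the vector fields
\[
\partial_t,\qquad e_j\times\nabla\phi,\qquad\chi\Theta\partial_z,\qquad
(1-\chi)\partial_j\qquad(j=1,2,3),
\]
and $Z^k$ denotes any product of $k$ of them.

Let $\cC$ be the class of families of smooth functions on $[0,T]\times\T^3$ such
that every $Z^kg$ is bounded uniformly in $\eta$. Put $\cC_k=\Theta^k\beta\,\cC$.
On the collar, the same classes are defined by $\partial_t$, $\Theta\partial_z$ and
the smooth vector fields on $\Gamma$. At a fixed time, set
\[
\|g\|^2=\int_{\T^3}\varrho|g|^2\dd y,\qquad\|g\|_m=\sum_{k\le m}\|Z^kg\|,
\]
where the sum runs over all products, including those that contain $\partial_t$.

\begin{lemma}\label{L1}
\begin{enumerate}
\item[\rm(i)] The algebra $\cC$ contains all smooth functions independent of $\eta$,
the powers $\Theta^r$ and $\beta^r$ with $r\ge0$, $\nabla\Theta$, $Z\log\Theta$,
$Z\log\beta$ and $Z\tau$. Moreover, $f\in\cC_1$.
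\item[\rm(ii)] The fields $\Theta\partial_j$, the commutators $[Z,Z']$, and all
smooth fields tangent to the level sets of $\phi$ near $\Gamma$ are combinations of
the fields $Z$ with coefficients in $\cC$.
\item[\rm(iii)] If $g\in\cC_2$, then $\|g\|_4\lesssim\eta^a$. For every smooth $g$,
\begin{equation}\label{sob}
|g|\lesssim\eta^{-a}\,\Theta\beta\,\|g\|_2.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Each of $\beta$, $\Theta'$, $\Theta\beta'/\beta$, $z/\Theta$ and
$(\Theta-\frac z{n+1})/(\Theta\beta)$ has the form $h(z/\eta)$, with
$(1+|\xi|)^k h^{(k)}(\xi)$ bounded for every $k$. Hence it belongs to $\cC$. By
\eqref{f0}, $f_0/\phi$ is smooth and supported in $\{\phi\le0\}$, where $\beta$ is
constant. This proves (i).

Part (ii) holds because the fields $e_j\times\nabla\phi$ span the tangent planes of
the level sets and annihilate $\Theta$, while $\Theta\simeq1$ away from $\Gamma$.

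By \eqref{w1}, $\varrho(\Theta^2\beta)^2\simeq\eta^{2a}\Theta^{3-\kappa}\lesssim\eta^{2a}$,
which gives the first claim of (iii). On a slab $|z-z_0|\le c\,\Theta(z_0)$ with $c$
small, the weights are comparable to constants. Rescale $z$ by $\Theta(z_0)$ and
apply $H^2\subset L^\infty$. Away from $\Gamma$, apply this embedding directly. We obtain
$|g|\lesssim(\varrho\Theta)^{-1/2}\|g\|_2$. Finally,
$(\varrho\Theta)^{-1/2}=P^{-1/2}\simeq\eta^{-a}\Theta^{\kappa/2}\beta$, and $\kappa>2$.
\end{proof}

\subsection{Structure of the reformulated system}
Introduce the normalized unknowns
\[
V=\big(w,\ \sqrt\Theta\,q,\ \sqrt{\Theta/\beta}\,\sigma,\ s\big),\qquad
\hat V=V/\Theta,
\]
and the singular operator
\[
\cL V=\Big(\Theta\nabla q+\lambda\nabla\phi,\ \
\sqrt\Theta\,\big(\dv w+\gamma^{-1}w\cdot\nabla\tau\big),\ \
-\sqrt{\Theta\beta}\,w\cdot\nabla\tau,\ \ 0\Big).
\]
By Lemma \ref{L1}, $\cL$ maps $\cC_k$ into $\cC_{k-1}$. We call a function of
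$\hat V$ {\it admissible} if it is a fixed smooth function of $\hat V$ and of
finitely many elements of $\cC$.

\begin{lemma}\label{L2}
Let $\cP(V)=(E_1,\sqrt\Theta E_2,\sqrt{\Theta\beta}E_3,E_4)$ and
$A=\operatorname{diag}(e^{-\Lambda}G,\gamma^{-1},1,1)$.
\begin{enumerate}
\item[\rm(i)] There is an admissible $H$ such that
\[
\cP(V)=A(\hat V)\cD V+\cL V+H(\hat V)V+(f,0,0,0).
\]
Moreover, $A$ is admissible, and $A\cD=\sum_Z\Phi_Z(\hat V)Z$ with admissible $\Phi_Z$.
\item[\rm(ii)] $\int\varrho\,\cL V\cdot V\dd y=0$ for every $V$.
\item[\rm(iii)] For each $Z$, there are matrices $m,m',m''\in\cC$ such that
$\tilde Z=Z+m$ satisfies
\begin{equation}\label{comm}
\cL\tilde Z=(Z+m')\cL+m''.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We divide the proof into three steps.

1. For some vector $c\in\cC$, we have
$\Lambda=\Theta^{-1/2}c\cdot V=\Theta^{1/2}c\cdot\hat V$. In particular,
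$\Lambda^2=(c\cdot\hat V)(c\cdot V)$. Hence the terms
\[
(1-e^{-\Lambda}-\lambda)\nabla\phi,\qquad(1-e^{-\Lambda})\Theta\nabla\log J,\qquad
(e^{-\Lambda}-1)f
\]
have the form $H(\hat V)V$. So do the terms with $B_1$, $B_2$ and $\nabla S$, and the
terms that arise when $w\cdot\nabla=(w/\Theta)\cdot\Theta\nabla$ falls on a weight.
Together with Lemma \ref{L1}(ii), this proves (i).

2. Since $\frac1{n+1}+\frac1\gamma=1$,
\[
\varrho\,\cL V\cdot V=P\Big(w\cdot\nabla q+q\dv w
+\big(\lambda+\tfrac q\gamma-\sigma\big)w\cdot\nabla\tau\Big)=\dv(Pqw).
\]
This proves (ii).

3. Consider the operator
\[
\cL_0U=\big(\nabla q+\lambda\nabla\tau,\ \varrho^{-1}\dv(\varrho w),\ w\cdot\nabla\tau\big).
\]
By \eqref{tau}, the first three components of $\cL V$ equal $RD\,\cL_0U$, where
\[
D=\operatorname{diag}\big(\Theta\mathbb I,\sqrt\Theta,\sqrt{\Theta\beta}\big),\qquad
R(g_1,g_2,g_3)=\big(g_1,\ g_2-\sqrt\beta\,g_3,\ -g_3\big).
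\]
Both $R$ and $R^{-1}$ belong to $\cC$. Let $\mathfrak L_Z$ be the Lie derivative,
where $w$ is a vector field, the first component of $\cL_0U$ is a one-form, and all
other components are scalars. Then
\begin{equation}\label{lie}
\mathfrak L_Z\cL_0U-\cL_0\mathfrak L_ZU=\Big(\lambda\nabla(Z\tau),\ \
w\cdot\nabla\big(\varrho^{-1}\dv(\varrho Z)\big),\ \ w\cdot\nabla(Z\tau)\Big).
\end{equation}
For $Z=\partial_t$ and $Z=e_j\times\nabla\phi$, the right-hand side is zero. For
$Z=\chi\Theta\partial_z$, we have
\[
Z\tau=\chi,\qquad\varrho^{-1}\dv(\varrho Z)=\chi+\Theta\dv(\chi\partial_z),
\]
and both gradients belong to $\cC$. For $Z=(1-\chi)\partial_j$, these two functions
belong to $\cC$ and are supported where $\Theta\simeq1$, so again their gradients
belong to $\cC$. In all cases, $RD$ times \eqref{lie} is a matrix in $\cC$ applied to $V$.

The Jacobian matrix of each $Z$ belongs to $\cC$. By Lemma \ref{L1}(i),
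$\mathfrak L_Z$ therefore acts on $V$ as $Z+m$, and
$RD\,\mathfrak L_Z(RD)^{-1}=Z+m'$, with $m,m'\in\cC$. This gives \eqref{comm}.
\end{proof}

\section{Uniform Estimates for the Reformulated Problem}
The goal of this section is the following result.

\begin{theorem}\label{T3}
There exists $T_*>0$ such that, for every $\eta\in(0,1]$, the system $\cP(V)=0$ has a
smooth solution on $[0,T_*]\times\T^3$ with
\begin{equation}\label{V}
|V|+|ZV|\lesssim\Theta\beta.
\end{equation}
\end{theorem}

\subsection{Construction of an approximate solution}
We begin with two ordinary differential equations across the front.

\begin{lemma}\label{L3}
Let $k\ge1$ be an integer, and let $g\in\cC_k$ on the collar. Each of the equations
\[
\Theta\partial_z\delta+\delta=g,\qquad\partial_z(\Theta\zeta)=g
\]
has a solution in $\cC_k$ on the collar.
\end{lemma}

\begin{proof}
We divide the proof into three steps.

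1. Take $\delta=P^{-1}\int_{z_0}^zP'g$, with $z_0=-4\ell$ if $k<\kappa$ and $z_0=0$
if $k>\kappa$. By \eqref{w1}--\eqref{w2},
\[
|P'g|\lesssim\eta^{2a}\Theta^{k-\kappa-1}\quad(z\le0),\qquad
|P'g|\lesssim\eta^a\Theta^{n+k-a}\quad(z\ge0).
\]
For $z\le0$, the choice of $z_0$ bounds the integral by
$C\eta^{2a}\Theta^{k-\kappa}\simeq P\Theta^k\beta$. Let $z\ge0$. Since $a<n+2$, we
have $n+1+k-a>0$, so the integral is at most
\[
C\eta^{n+1+k}+C\eta^a\Theta^{n+1+k-a}\lesssim\eta^a\Theta^{n+1+k-a}\simeq P\Theta^k\beta.
\]
Thus $|\delta|\lesssim\Theta^k\beta$.

2. Take $\zeta=\Theta^{-1}\int_{z_1}^zg$, with $z_1=4\ell$ if $k+1<a$ and $z_1=0$ if
$k+1>a$. For $z\ge0$, we have $|g|\lesssim\eta^a\Theta^{k-a}$, and the choice of
$z_1$ bounds the integral by $C\eta^a\Theta^{k+1-a}\simeq\Theta^{k+1}\beta$. For
$z\le0$, it is at most $C\eta^{k+1}+C\Theta^{k+1}$. Thus $|\zeta|\lesssim\Theta^k\beta$.

3. Time derivatives and vector fields on $\Gamma$ commute with both formulas.
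Derivatives $\Theta\partial_z$ are then estimated from the equations themselves.
\end{proof}

\begin{lemma}\label{L4}
There exists $V_{\rm app}\in\cC_1$ such that $\cP(V_{\rm app})\in\cC_5$.
\end{lemma}

\begin{proof}
Write $U\in\mathcal X_k$ if $w$, $w\cdot\nabla\tau$, $q$, $\sigma/\beta$ and $s$ all
belong to $\cC_k$. It suffices to find $U\in\mathcal X_1$ with $E(U)\in\cC_5$. By
Lemma \ref{L1}, $E(0)=(f,0,0,0)\in\cC_1$. Suppose that $U_0\in\mathcal X_1$ and
$r:=-E(U_0)\in\cC_k$ for some $k\ge1$. We construct a correction in $\mathcal X_k$
that raises $k$ by one. We divide the proof into three steps.

1. {\it The principal part.} On the collar, write
$w=w_\parallel+\Theta\omega\,\partial_z$, where $w_\parallel$ is tangent to the level
sets of $\phi$ and $\omega=w\cdot\nabla\tau$. If $U\in\mathcal X_k$, then
$w\cdot\nabla$ is a combination of the fields $Z$ with coefficients in $\cC_k$.
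Consequently,
\begin{equation}\label{princ}
E(U_0+U)-E(U_0)-\mathcal EU\in\cC_{k+1},
\end{equation}
where
\begin{align*}
\mathcal E_1U&=G\partial_tw_\parallel+B_1w_\parallel+(\Theta\partial_zq+\Lambda)\nabla\phi,\\
\mathcal E_2U&=\gamma^{-1}(\partial_tq+\omega)+\dv w_\parallel+\partial_z(\Theta\omega),\\
\mathcal E_3U&=\beta^{-1}\partial_t\sigma-\omega,\qquad
\mathcal E_4U=\partial_ts+w_\parallel\cdot\nabla S.
\end{align*}
Indeed, each omitted term is an element of $\cC_k$ multiplied by $\Theta$ or by an
element of $\cC_1$.

2. {\it Solution of $\mathcal EU=r$.} The tangential part of $\mathcal E_1U=r_1$ is a
linear ordinary differential equation in $t$ for $w_\parallel$. Its coefficients are
smooth and independent of $\eta$, and $G$ is positive definite. With zero initial
value, it has a solution $w_\parallel\in\cC_k$. Next, put
\[
s=\int_0^t(r_4-w_\parallel\cdot\nabla S),\qquad\omega=\partial_t\zeta,\qquad
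\sigma=\beta\Big(\zeta+\int_0^tr_3\Big),\qquad q=\delta-\zeta,
\]
with $\delta$ and $\zeta$ to be chosen. The third and fourth equations then hold.
Since $\Theta'=\frac1{n+1}-\beta$, the second equation and the normal part of the
first one follow from
\[
\partial_z(\Theta\zeta)+\frac\delta\gamma=g_1,\qquad
\Theta\partial_z\delta+\frac\delta{n+1}-\partial_z(\Theta\zeta)=g_2,
\]
where $g_1,g_2\in\cC_k$ are given by
\[
g_1=\int_0^t(r_2-\dv w_\parallel),\qquad
g_2=\frac{\nabla\phi}{|\nabla\phi|^2}\cdot(r_1-G\partial_tw_\parallel-B_1w_\parallel)
-s-\beta\int_0^tr_3.
\]
The sum of the two equations is $\Theta\partial_z\delta+\delta=g_1+g_2$. Lemma
\ref{L3} gives first $\delta\in\cC_k$ and then $\zeta\in\cC_k$. Hence
$U\in\mathcal X_k$ on the collar.

3. {\it Cutoff.} By \eqref{princ}, $E(U_0+\chi U)\in\cC_{k+1}$ where
$|\phi|\le2\ell$. Elsewhere it belongs to $\cC_k$, which coincides there with
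$\cC_{k+1}$. Four such corrections complete the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}
We divide the proof into five steps.

1. {\it The equation for the remainder.} Let $V=V_{\rm app}+W$ and $\hat W=W/\Theta$.
Since $V_{\rm app}\in\Theta\cC$, Lemma \ref{L2}(i) and the mean value theorem turn
$\cP(V)=0$ into
\begin{equation}\label{W}
A\cD W+\cL W=H_1(\hat W)W-\cP(V_{\rm app}),\qquad W|_{t=0}=0.
\end{equation}
Here $A$ and $\cD$ are evaluated at $V$, and $A$, $H_1$ and the coefficients
$\Phi_Z$ are admissible functions of $\hat W$. The principal part of $\cL V$ is
$\sqrt\Theta(\nabla V_2,\dv V_1,0,0)$. For fixed $\eta$, \eqref{W} is therefore a
symmetric hyperbolic system with smooth coefficients, and $\|\cdot\|_4$ controls the
$H^4$ norm. By Lemma \ref{A1}, a smooth solution exists as long as $\|W\|_4$ stays bounded.

2. {\it The initial norm.} Differentiate \eqref{W} in time. Since
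$\cP(V_{\rm app})\in\cC_5$ and $\cL\cC_k\subset\cC_{k-1}$, induction gives
$\partial_t^jW|_{t=0}\in\cC_{6-j}$ for $1\le j\le4$. Lemma \ref{L1}(iii) yields
\begin{equation}\label{init}
\|W(0)\|_4+\sup_{0\le t\le T}\|\cP(V_{\rm app})\|_4\lesssim\eta^a.
\end{equation}

3. {\it Products.} Suppose that, on some time interval starting at $0$,
\begin{equation}\label{boot}
\|W\|_4\le K\eta^a,
\end{equation}
where $K$ will be fixed below. By \eqref{sob},
\begin{equation}\label{pt}
|Z^jW|\lesssim K\Theta\beta,\qquad|Z^j\hat W|\lesssim K\qquad(j\le2).
\end{equation}
We claim that, for every admissible $\Phi$,
\begin{equation}\label{prod}
\big\|Z^i\big(\Phi(\hat W)\big)\,Z^jW\big\|\le C_K\eta^a\qquad
(i\le4,\ j\le4,\ i+j\le5).
\end{equation}
Indeed, the chain rule gives products of $Z^jW$ with derivatives of $\hat W$ of total
order at most $i$. At most one factor has more than two derivatives. Write
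$W=\Theta\hat W$ and attach the weight $\Theta$ to the factor of highest order. That
factor is controlled by \eqref{boot}, and the others by \eqref{pt}.

4. {\it Energy estimates.} Let $W_k=\tilde Z^kW$ with $k\le4$. Iterating
\eqref{comm}, we see that $\cL W_k-\tilde Z^k\cL W$ is a combination, with
coefficients in $\cC$, of $Z^j\cL W$ and $Z^jW$ with $j<k$. In these terms, replace
$\cL W$ by
\[
-\sum_Z\Phi_Z(\hat W)ZW+H_1(\hat W)W-\cP(V_{\rm app}).
\]
By Lemma \ref{L1}(ii), the commutator $[A\cD,\tilde Z^k]W$ also consists of terms of
the type \eqref{prod}. Hence
\[
\|A\cD W_k+\cL W_k\|\le C_K\eta^a.
\]
Set $\mathcal N=\sum_{k\le4}\int\varrho\,AW_k\cdot W_k\dd y$. By \eqref{pt}, the matrix
$\partial_tA+\varrho^{-1}\sum_j\partial_j(\varrho w^jA)$ is bounded by $C_K$. The
contribution of $\cL$ vanishes by Lemma \ref{L2}(ii). Therefore
\begin{equation}\label{N}
\mathcal N'(t)\le C_K\eta^{2a}.
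\end{equation}

5. {\it Conclusion.} Since $W(0)=0$, \eqref{pt} gives $|\hat W|\le CKt\le1$ for
$t\le(CK)^{-1}$. For these times, $\mathcal N\simeq\|W\|_4^2$ with constants
independent of $K$. By \eqref{init} and \eqref{N},
\[
\|W(t)\|_4^2\le(C_0+C_Kt)\eta^{2a},
\]
with $C_0$ independent of $K$. Take $K^2=4C_0$, and then $T_*\le\min\{T,(CK)^{-1}\}$
with $C_KT_*\le C_0$. This improves \eqref{boot} strictly, so the solution exists and
satisfies \eqref{boot} on $[0,T_*]$. Estimate \eqref{V} follows from \eqref{pt} and
$V_{\rm app}\in\cC_1$. \qed

\section{Proof of Theorem \ref{T1}}
Define $(u^\eta,p^\eta,\theta^\eta)$ by \eqref{ans}, with $V$ from Theorem \ref{T3},
and let $\rho^\eta=p^\eta/\theta^\eta$. This is a smooth positive solution of
\eqref{E} on $[0,T_*]\times\T^3$. We divide the estimates into two steps.

1. {\it Lipschitz bounds.} By \eqref{V} and Lemma \ref{L1},
\[
|w|+\Theta|\nabla w|\lesssim\Theta\beta,\qquad
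|q|+|\Lambda|+\Theta|\nabla\Lambda|\lesssim\sqrt\Theta\,\beta.
\]
Since $\Theta$ and $\nabla\Theta$ are bounded, \eqref{lip} follows.

2. {\it Convergence.} On $\Omega$, \eqref{data} and \eqref{w1}--\eqref{w2} give
\[
|(u^\eta-u)\circ X|+|(\theta^\eta-\theta)\circ X|\lesssim\Theta\beta
\simeq\eta^a\Theta^{1-a}\lesssim\eta.
\]
Since $\rho^\eta\circ X=\varrho J^{-1}e^{q-\Lambda-S}$, we also have on $\Omega$
\[
|(\rho^\eta-\rho)\circ X|\lesssim\Theta^n\beta\lesssim\eta^{\min\{n,a\}}.
\]
Outside $\Omega$, $\rho^\eta\circ X\simeq\eta^{2a}\Theta^{-\kappa-1}\lesssim\eta^n$.
This proves \eqref{rate}. \qed

\section{Hydrodynamic Limit as $\epsilon\to0$}

\subsection{The limit for a flow without vacuum}
The next lemma is essentially the theorem of Caflisch \cite{Caf}, and the proof uses
his decomposition of the remainder. We include it because we need both nonnegative
solutions and an arbitrary ratio $\max\theta/\min\theta$. That ratio is restricted in
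\cite{GJJ}, and it is unbounded for our flows as $\eta\to0$.

We write $|\cdot|$ for the norm of $L^2(\R^3_v)$, $|\cdot|_\pm$ for that of
$L^2(\langle v\rangle^{\pm1}\dd v)$, and $Q_s(F,G)=Q(F,G)+Q(G,F)$.

\begin{lemma}\label{L5}
Let $(\rho,u,\theta)$ be a smooth solution of \eqref{E} on $[0,T]\times\T^3$ with
$\gamma=\frac53$ and $\rho,\theta>0$. Put $M=M_{[\rho,u,\theta]}$ and
$\m(v)=\exp(-|v|^2/(8\max\theta))$. For small $\epsilon$, equation \eqref{B} has a
solution $F\ge0$ with $F/\sqrt\m\in C([0,T];H^2(\T^3;L^2(\R^3)))$ and
\[
\sup_{[0,T]\times\T^3}\big|(F-M)/\sqrt\m\big|\le C\epsilon.
\]
\end{lemma}

\begin{proof}
Constants may depend on the flow. Note that $M\le C\m^3$. We divide the proof into
four steps.

1. {\it Decomposition.} Let $\mathcal T=\partial_t+v\cdot\nabla_x$, and let
$F_{\rm app}=M+\sum_{j=1}^3\epsilon^jF_j$, with $F_j$ from Lemma \ref{A3}. The residual
$r=\epsilon^{-1}Q(F_{\rm app},F_{\rm app})-\mathcal TF_{\rm app}$ and its
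$x$-derivatives are pointwise $O(\epsilon^3\m)$. We seek
\[
F=F_{\rm app}+\sqrt\m\,\mathcal R,\qquad\mathcal R=\sqrt{M/\m}\,g+h.
\]
Write $\m^{-1/2}Q_s(M,\sqrt\m\,h)=-\nu h+\mathcal Kh$, with $\nu$, $\mathbf L$ and
$\mathbf Q$ as in Lemma \ref{A2}. It suffices to solve
\begin{equation}\label{gh}
\begin{split}
\mathcal Tg+\epsilon^{-1}\mathbf Lg&=\epsilon^{-1}\sqrt{\m/M}\,\mathbf 1_{|v|\le R_0}\mathcal Kh,\\
\mathcal Th+\epsilon^{-1}\nu h&=\epsilon^{-1}\mathbf 1_{|v|>R_0}\mathcal Kh
-\m^{-1/2}(\mathcal T\sqrt M)g+\Sigma,
\end{split}
\end{equation}
where
\begin{equation}\label{Sig}
\Sigma=\epsilon^{-1}\m^{-1/2}Q_s(F_{\rm app}-M,\sqrt\m\,\mathcal R)
+\epsilon^{-1}\mathbf Q(\mathcal R,\mathcal R)+\m^{-1/2}r.
\end{equation}

Choose a smooth $0\le\psi\le1$ with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$.
We take
\[
F|_{t=0}=\psi(\epsilon^{-8}M)F_{\rm app},\qquad g|_{t=0}=0.
\]
Where $M\ge\epsilon^8$, the difference $F_{\rm app}-M$ is pointwise at most
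$C\epsilon M^{15/16}\le C\sqrt\epsilon\,M$ in absolute value. Thus $F|_{t=0}\ge0$.
Where $M\le2\epsilon^8$, we have $M^{15/16}\le C\epsilon^4\m^{21/16}$. Thus
$h|_{t=0}=O(\epsilon^4)$ in $H^2_xL^2_v$.

2. {\it The linear estimate.} In this proof, let
$\|g\|^2=\sum_{|\alpha|\le2}\int|(\epsilon\partial_x)^\alpha g|^2\dd x$, and define
$\|g\|_\pm$ in the same way. Regard $\Sigma$ as given.

The kernels of $\mathcal K$, of $\mathbf K$ and of their $x$-derivatives are dominated
by a multiple of that of $\overline{\mathbf K}$. These operators are therefore bounded
on $L^2_v$. Also $|\partial_x^\alpha\nu|\le C\langle v\rangle$ pointwise. Each
commutator with $\epsilon\partial_x$ gains a factor $\epsilon$. For fixed $\epsilon$,
\eqref{gh} is a bounded perturbation of a damped transport system and is uniquely solvable.

Fix $R_0$ so large that $\mathbf 1_{|v|>R_0}\mathcal K$ is absorbed by
$\nu\simeq\langle v\rangle$. For small $\epsilon$, the second equation gives
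\[
\frac{\rm d}{{\rm d}t}\|h\|^2+\frac c\epsilon\|h\|_+^2
\le C\epsilon\big(\|g\|^2+\|\Sigma\|_-^2\big).
\]
In the first equation, the commutators contribute at most $C\|g\|_+^2$. Since
$|\mathbf Pg|_+\le C|g|$, the coercivity of $\epsilon^{-1}\mathbf L$ absorbs this term
up to $C\|g\|^2$. Hence
\[
\frac{\rm d}{{\rm d}t}\|g\|^2\le C\|g\|^2+C\epsilon^{-1}\|h\|\,\|g\|.
\]
It follows that $\mathcal N=\|g\|^2+\epsilon^{-1}\|h\|^2$ satisfies
$\mathcal N'+c\epsilon^{-2}\|h\|_+^2\le C\mathcal N+C\|\Sigma\|_-^2$. For large $L$,
\begin{equation}\label{lin}
\begin{split}
[g,h]^2&:=\sup_{t\le T}e^{-Lt}\mathcal N
+\int_0^Te^{-Lt}\big(L\mathcal N+\epsilon^{-2}\|h\|_+^2\big)\dd t\\
&\le C\mathcal N(0)+C\int_0^Te^{-Lt}\|\Sigma\|_-^2\dd t,
\end{split}
\end{equation}
with $C$ independent of $L$ and $\epsilon$. By Step 1, $\mathcal N(0)\le C\epsilon^7$.

3. {\it Contraction.} Lemma \ref{A2} and the Sobolev inequalities at scale $\epsilon$ give
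\[
\|\mathbf Q(f_1,f_2)\|_-\le C\epsilon^{-3/2}\big(\|f_1\|_+\|f_2\|+\|f_1\|\,\|f_2\|_+\big).
\]
The first term of \eqref{Sig} is bounded in $\|\cdot\|_-$ by $C\|\mathcal R\|_+$. Moreover,
\[
\int_0^Te^{-Lt}\|\mathcal R\|_+^2\dd t\le C(L^{-1}+\epsilon^2)[g,h]^2,\qquad
\sup_{t\le T}\|\mathcal R\|\le C_L[g,h].
\]
Consider the map that sends $(g,h)$ to the solution of \eqref{gh} with source
\eqref{Sig}. By \eqref{lin}, the image of $0$ has norm at most $C_1\epsilon^3$. On
the ball of radius $2C_1\epsilon^3$, the Lipschitz constant is at most
\[
C(L^{-1/2}+\epsilon)+C_L\,\epsilon^{-5/2}\epsilon^3.
\]
This is less than $\frac12$ if $L$ is large and then $\epsilon$ is small. The fixed
point solves \eqref{B} and satisfies
\begin{equation}\label{R}
\sup_{t,x}|\mathcal R|\le C\epsilon^{3/2},\qquad\sup_x|\mathcal R|_+\in L^2(0,T).
\end{equation}
This proves the asserted bound.

4. {\it Nonnegativity.} Let $\mathsf f=F/\sqrt\m$, and let $\mathsf f_-$ be its
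negative part. We have
\[
\epsilon\mathcal T\mathsf f+\nu[F]\mathsf f=\mathbf Q_+(\mathsf f,\mathsf f),
\]
where $\nu[F]\ge c\langle v\rangle$ because $F$ is close to $M$. Pointwise, the
absolute value of $\mathsf f$ exceeds that of $\mathcal R$ by at most $C\sqrt\m$.
Multiply by $-\mathsf f_-$. Only products with one negative factor contribute to the
upper bound for the right-hand side, so Lemma \ref{A2} gives
\[
\epsilon\frac{\rm d}{{\rm d}t}\int|\mathsf f_-|^2\dd x+c\int|\mathsf f_-|_+^2\dd x
\le C\int\big(|\mathsf f_-|^2+|\mathcal R|\,|\mathsf f_-|_+^2
+|\mathcal R|_+|\mathsf f_-|\,|\mathsf f_-|_+\big)\dd x.
\]
By \eqref{R}, Young's inequality and Gronwall's inequality, $\mathsf f_-=0$.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
We divide the proof into two steps.

1. Let $M^\eta=M_{[\rho^\eta,u^\eta,\theta^\eta]}$, and fix $k\ge0$ and $d>0$. Where
$\rho\le d$, estimates \eqref{lip}--\eqref{rate} give
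\[
\int\langle v\rangle^k\big(M^\eta+M_{[\rho,u,\theta]}\big)\dd v\le C_k(d+\eta).
\]
Where $\rho>d$, the temperature $\theta$ is bounded below, and the parameters of
$M^\eta$ converge uniformly to $(\rho,u,\theta)$. Hence
\begin{equation}\label{Meta}
\lim_{\eta\to0}\ \sup_{[0,T_*]\times\T^3}\int\langle v\rangle^k
\big|M^\eta-M_{[\rho,u,\theta]}\big|\dd v=0.
\end{equation}

2. Apply Lemma \ref{L5} on $[0,T_*]$ to the flow with $\eta=1/j$, and call the
solution $F^{\epsilon,j}$. There is a sequence $\epsilon_j$, strictly decreasing to
$0$, such that $F^{\epsilon,j}$ exists for $\epsilon\le\epsilon_j$ and satisfies
\[
\sup_{[0,T_*]\times\T^3}\int\langle v\rangle^j\big|F^{\epsilon,j}-M^{1/j}\big|\dd v\le\frac1j.
\]
Set $F^\epsilon=F^{\epsilon,j}$ for $\epsilon_{j+1}<\epsilon\le\epsilon_j$. Then
\eqref{lim} follows from \eqref{Meta}. \qed

\subsection{Proof of Corollary \ref{C1}}
For fixed $\eta$, this is the classical inviscid limit without vacuum or boundary
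\cite{KM,Kaw}. Solve \eqref{NSF} with the initial data of
$(\rho^\eta,u^\eta,\theta^\eta)$, and let $d=(d_\rho,d_u,d_\theta)$ be the difference
of the two solutions. Let $\mathcal N$ be the $H^3$ energy of $d$ with the symmetrizer
$\operatorname{diag}(\theta/\rho,\rho\mathbb I,n\rho/\theta)$. As long as $\mathcal N$
is small,
\[
\mathcal N'+c_\eta\epsilon\|\nabla(d_u,d_\theta)\|_{H^3}^2\le C_\eta(\mathcal N+\epsilon^2),
\qquad\mathcal N(0)=0.
\]
Thus, for small $\epsilon$, the solution exists on $[0,T_*]$ and
$\|d\|_{H^3}\le C_\eta\epsilon$. The diagonal argument of \S6.2, together with
\eqref{lip}--\eqref{rate}, completes the proof. \qed

\appendix
\section{Some Basic Lemmas}

\begin{lemma}[\cite{Maj}]\label{A1}
A quasilinear symmetric hyperbolic system on $\T^3$ with smooth coefficients and
smooth data has a unique local smooth solution. The solution extends as long as it
remains in a compact subset of the state space and its $H^4$ norm remains bounded.
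\end{lemma}

In the next lemma, $\mathsf b=|(v-v_*)\cdot e|$, integrals are taken in $(e,v_*)$, and
$\nu[F]=\iint\mathsf b\,F_*$.

\begin{lemma}[\cite{Grad,CIP}]\label{A2}
Let $M$ be a Maxwellian whose parameters lie in a compact subset of
$(0,\infty)\times\R^3\times(0,\infty)$, and let $\m$ be a fixed Maxwellian.
\begin{enumerate}
\item[\rm(i)] We have $\nu:=\nu[M]\simeq\langle v\rangle$ and
$\mathbf Lg:=-M^{-1/2}Q_s(M,\sqrt Mg)=\nu g-\mathbf Kg$, where
\[
\mathbf Kg=\iint\mathsf b\sqrt{M_*}\Big(\sqrt{M'}g'_*+\sqrt{M'_*}\,g'-\sqrt Mg_*\Big).
\]
If $\mathbf P$ is the orthogonal projection onto the span of $(1,v,|v|^2)\sqrt M$, then
$\langle\mathbf Lg,g\rangle\ge c|(I-\mathbf P)g|_+^2$.
\item[\rm(ii)] The operator $\overline{\mathbf K}$ obtained from $\mathbf K$ by
replacing $M$ with $\m$, and the minus sign with a plus sign, is bounded on $L^2(\R^3)$.
\item[\rm(iii)] Both $\mathbf Q(f,g)=\m^{-1/2}Q(\sqrt\m f,\sqrt\m g)$ and its gain
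part $\mathbf Q_+(f,g)$ are bounded in $|\cdot|_-$ by $C(|f|_+|g|+|f|\,|g|_+)$.
\end{enumerate}
\end{lemma}

Part (iii) follows from the Cauchy--Schwarz inequality in
$\iiint\mathsf b\sqrt{\m_*}f'_*g'h$ and the change of variables $(v,v_*)\mapsto(v',v'_*)$.

\begin{lemma}[\cite{Caf}; {\cite[Theorem 1.3]{JLT}}]\label{A3}
Let $F_0=M$ be the Maxwellian of a smooth positive solution of \eqref{E} on
$[0,T]\times\T^3$ with $\gamma=\frac53$. There are functions $F_1,F_2,\dots$ such that
\[
(\partial_t+v\cdot\nabla_x)F_j=\sum_{i+l=j+1}Q(F_i,F_l)\qquad(j\ge0).
\]
For every multi-index $\alpha$, the function $\partial_{t,x}^\alpha F_j$ is bounded
pointwise by $C_{\alpha,j}M^{15/16}$.
\end{lemma}

The estimates in \cite{JLT} are pointwise in $(t,x)$ and allow any exponent below $1$.
They assume that the fluid parts of the $F_j$ are smooth and bounded. This holds on
$\T^3$, since those parts solve linear symmetric hyperbolic systems with smooth
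coefficients and, for example, zero initial data.

\end{document}
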